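\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}

\newcommand{\ve}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\bg}{\mathbf g}
\newcommand{\bh}{\mathbf h}
\newcommand{\bn}{\mathbf n}
\newcommand{\X}{\mathcal X}
\newcommand{\V}{\mathcal V}
\newcommand{\K}{\mathcal K}
\newcommand{\T}{\mathcal T}

\begin{document}
\title[Generic apparent horizons in vacuum]{Generic regularity and bifurcation theorems for apparent horizons in vacuum}
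\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for an open dense set of asymptotically flat vacuum initial data, evolved for a finite time in maximal or wave gauge, the apparent horizon is a smooth spacelike tube apart from finitely many jumps. Each jump is caused by a quadratic fold or by a self-contact. We also show, in every dimension, that folds are the only generic degeneracies of simple marginally outer trapped surfaces, and that the genericity assumption of Andersson, Mars, Metzger, and Simon holds for generic vacuum data.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

On a given time slice, a black hole is usually located by its apparent horizon, and one would like to know how this surface moves. The first general result was obtained by L.~Andersson, M.~Mars, and W.~Simon \cite{AMS05,AMS08}, who showed that a strictly stable marginally outer trapped surface extends to a smooth tube of such surfaces. Andersson and J.~Metzger \cite{AM} then proved that the apparent horizon of a three-dimensional slice is smooth and stable. It need not be strictly stable, however, and it can jump, as it must before two black holes touch \cite{AMMS}.

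Recall that a two-sided hypersurface $S$ in an initial data set $(M^n,g,k)$, with unit normal $\nu$ and second fundamental form $A$, has \emph{null second fundamental form} and \emph{null expansion}
\[
\chi=A+k|_{TS},\qquad \theta=\tr_S\chi=H+\tr_Sk .
\]
A closed immersed $S$ with $\theta=0$ is a \emph{marginally outer trapped surface} (\emph{MOTS}). The linearization $L$ of $\theta$ under normal variations is its \emph{stability operator}. In a spacetime foliated by asymptotically flat slices $M_t$, the \emph{apparent horizon} $\Sigma_t$ is the boundary of the union of all domains in $M_t$ whose boundaries have $\theta\le0$.

Andersson, Mars, Metzger, and Simon \cite[Section 6]{AMMS} expected the jump times to be discrete and asked how regular the horizon is between them. Their answer is conditional on a ``genericity assumption,'' which in vacuum says that $\chi\not\equiv0$ on the relevant marginally stable MOTS. This assumption produces a smooth tube tangent to the slice, but does not control the order of tangency. Recently, Y.-C.~Xie and V.~Prasad \cite{XP1,XP2} derived a square-root law for the formation of a common horizon, and confirmed it numerically. Their derivation assumes in addition that the tangency is quadratic. I.~Booth, G.~Cox, and C.~M.~Okpala \cite{BCO} showed that transcritical and pitchfork bifurcations of MOTS also occur, in families of symmetric spacetimes. To our knowledge, it has remained open whether either assumption holds for generic solutions of the Einstein equations.

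We prove that both do, and deduce the generic structure of the apparent horizon. We work in one of two gauges. In the \emph{maximal gauge}, the space $\X$ of initial states consists of the asymptotically flat vacuum data with $\tr k=0$, and all slices are maximal. Here the data determine the foliation, so there is nothing else to perturb. In a \emph{wave gauge}, $\X$ consists of all asymptotically flat vacuum data together with an initial lapse and shift. Every asymptotically flat foliation arises from some wave gauge. In both cases $\X$ is a Baire space, and the set $\X_T$ of states whose evolution exists on $[0,T]$ is open. Precise definitions are in Section~\ref{S2}.

\begin{thm}[Structure of generic apparent horizons]\label{horizon}
Let $n=3$ and $T>0$. For each state in an open dense subset of $\X_T$, there is a finite set $\mathcal J\subset(0,T)$ such that the following hold.
\begin{enumerate}
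\item Over each component of $(0,T)\setminus\mathcal J$, the apparent horizons $\Sigma_t$ are empty, or else they are strictly stable and sweep out a smooth spacelike hypersurface.
\item Let $t_0\in\mathcal J$. As $t\uparrow t_0$, $\Sigma_t$ converges smoothly to an embedded, strictly stable, possibly empty MOTS $\Sigma^-$. As $t\downarrow t_0$, it converges smoothly to an immersed stable MOTS $\Sigma^+\neq\Sigma^-$. Either $\Sigma^+$ has a component that is not strictly stable, or $\Sigma^+$ touches itself from the inside. If $\Sigma^+$ is embedded, then $\Sigma^+=\Sigma_{t_0}$.
\item Near a strictly stable component of $\Sigma^+$, the horizon depends smoothly on $t$ up to $t_0$. Near any other component, it depends smoothly on $\sqrt{t-t_0}$, and its height $u$ over $\Sigma^+$ and its principal eigenvalue $\lambda$ satisfy
\[
u=\sqrt{t-t_0}\,\phi+O(t-t_0),\qquad \lambda=c\sqrt{t-t_0}+O(t-t_0),
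\]
where $\phi>0$, $L\phi=0$, and $c>0$.
\end{enumerate}
\end{thm}

\begin{rk}
The possibility of self-contact was noted in \cite{AMMS}, and we do not decide whether it occurs for an open set of data. It cannot occur if the inner expansion $\tr_Sk-H$ of $\Sigma^+$ is negative (Remark~\ref{contact}). The theorem says nothing about the behavior near a time at which the foliation breaks down.
\end{rk}

Theorem~\ref{horizon} rests on a result about MOTS that need not be stable, embedded, or outermost. A MOTS is \emph{nondegenerate} if $L$ is invertible. It is a \emph{fold} if the nearby MOTS in all nearby slices form a regular curve, on which $t$ has a nondegenerate critical point. So a fold is the creation or annihilation of a pair of MOTS. A connected MOTS is \emph{simple} if it is not a multiple cover (see Definition~\ref{def:fold}).

\begin{thm}[Generic bifurcations are folds]\label{folds}
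Let $n\ge3$. For each state in a residual subset of $\X$, every simple MOTS in every slice of the evolution is nondegenerate or a fold.
\end{thm}

Our last result concerns all surfaces in the evolved spacetime, whether or not they lie in a slice.

\begin{thm}[Generic shear]\label{shear}
Let $n\ge3$. The evolution of each state in a residual subset of $\X$ contains no spacelike submanifold of codimension two whose null second fundamental form vanishes to infinite order at a point.
\end{thm}

In particular, such a spacetime contains no piece of an isolated or Killing horizon, and the genericity assumption of \cite{AMMS} holds for every MOTS in every slicing of it.

Theorem~\ref{folds} is a one-parameter relative of B.~White's bumpy metric theorem \cite{White}. Transversality arguments for MOTS appear in \cite{Espinar,ECS}, and a jet-counting proof of a genericity condition appears in \cite{Larsson}, but in those works the ambient geometry is varied freely. Here the variations must solve the constraint equations, and the maximal gauge does not allow us to move the slices. We therefore argue by duality. A linear relation among the variations of $\theta$ and $L$ gives rise to a multiplier for the constraints, which solves an overdetermined system off the surface and must vanish in the exterior. The multiplier argument for the constraints alone is due to J.~Corvino and R.~Schoen \cite{CS}. It was extended to the constraints together with the null expansion of a \emph{boundary} by D.~A.~Lee, M.~Lesourd, and R.~Unger \cite{LLU}. For an interior surface, the multiplier could survive in the enclosed region. We show that its jump across the surface would then force $\chi=0$, which Theorem~\ref{shear} excludes. See \cite{BCS} for the related fact that Killing fields are not generic.

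\section{Preliminaries}\label{S2}

\subsection{Notation and definitions}

Let $M^n$, $n\ge3$, be a connected manifold without boundary, which outside a compact set consists of finitely many (at least one) Euclidean ends. Fix a metric $\overline g$ that is Euclidean on the ends, a smooth function $r\ge1$ equal to $|x|$ near infinity, and $q\in(\frac{n-2}2,n-2)$. The weighted Sobolev space $H^s_a$ has the norm
\[
\|u\|^2_{H^s_a}=\sum_{j\le s}\int_M r^{2j-2a-n}|\overline\nabla^ju|^2,
\]
and $H^\infty_a=\bigcap_sH^s_a$. \emph{Vacuum data} are pairs with $g\in\overline g+H^\infty_{-q}$ positive definite, $k\in H^\infty_{-q-1}$, and
\[
\Phi(g,k):=\big(R_g-|k|^2+(\tr k)^2,\ \Div k-d\tr k\big)=0 .
\]
A \emph{slab} is a metric
\[
\bg=-N^2dt^2+g_{ij}(dx^i+\beta^idt)(dx^j+\beta^jdt)
\]
on $I\times M$, where $I$ is an open interval, $N>0$, the fields $g-\overline g$, $N-1$, $\beta$ are in $C^\infty(I;H^\infty_{-q})$, and $k\in C^\infty(I;H^\infty_{-q-1})$. Here $k=\langle\nabla_\cdot\bn,\cdot\rangle$, where $\bn$ is the future unit normal of $M_t=\{t\}\times M$.

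\begin{defn}
A vacuum slab is in the \emph{maximal gauge} if $\tr k=0$ and $\beta=0$. Its \emph{state} at time $t$ is then $(g,k)$. Given any reference slab $\hat\bg$ on $\hat I\times M$ with $0\in\hat I$, a vacuum slab $\bg$ with $I\subset\hat I$ is in the corresponding \emph{wave gauge} if the identity is a wave map from $\bg$ to $\hat\bg$. Its state is then $(g,k,N,\beta)$.
\end{defn}

We fix one of these gauges. Thus $\X$ is either the space of vacuum data with $\tr k=0$, or the space of vacuum data together with $0<N\in1+H^\infty_{-q}$ and $\beta\in H^\infty_{-q}$. It is a closed subset of an open subset of a separable Fr\'echet space, hence separable and completely metrizable. A \emph{smooth family through} $\zeta\in\X$ is a map $a\mapsto\zeta_a\in\X$, defined near the origin of some $\mathbb R^j$, which is smooth in each weighted Sobolev norm and has $\zeta_0=\zeta$.

We use the following form of Cauchy stability. Appendix~\ref{app} derives it from the standard hyperbolic theory.

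\begin{prop}\label{evolution}
Fix an initial time $t_0$ (in $\hat I$, for a wave gauge). Each $\zeta\in\X$ is the state at time $t_0$ of a unique vacuum slab $\bg_\zeta$ in the chosen gauge with maximal interval $I_\zeta\ni t_0$. If $J\subset I_\zeta$ is compact, then $J\subset I_{\zeta'}$ for $\zeta'$ near $\zeta$. The restriction of $\bg_{\zeta'}$ to $J\times M$ depends continuously on $\zeta'$, and smoothly along smooth families.
\end{prop}

Unless stated otherwise the initial time is $0$, and $\X_T=\{\zeta:[0,T]\subset I_\zeta\}$. Applying the proposition backwards in time, we see that \emph{every smooth family through the state of $\bg_\zeta$ at a time $t\in I_\zeta$ is induced by a smooth family through $\zeta$}. So we may always make our perturbations on the slice of interest.

\subsection{Marginally outer trapped surfaces}

Let $\iota:S\to M$ be an immersed closed hypersurface with unit normal $\nu$ in vacuum data, and let $\omega=k(\nu,\cdot)|_{TS}$. The derivative of $\theta$ under the variation $f\nu$ is \cite[Section 2.2]{AEM}
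\begin{equation}\label{L}
Lf=-\Delta_Sf+2\omega(\nabla f)+\big(\tfrac12R_S-\tfrac12|\chi|^2+\Div_S\omega-|\omega|^2+\theta\tr k-\tfrac12\theta^2\big)f .
\end{equation}
If a MOTS is moved into nearby slices with normal velocity $b\bn+v\nu$, then \cite[Lemma 3.2]{AMS08}
\begin{equation}\label{Ray}
\delta\theta=L(v-b)-b|\chi|^2 .
\end{equation}
When $S$ is connected, $L$ has a real simple \emph{principal eigenvalue} $\lambda$ of least real part, and both $L$ and $L^*$ have positive eigenfunctions for it. If $\lambda>0$ and $Lf\ge0$ with $Lf\not\equiv0$, then $f>0$ \cite[Lemmas 4.1, 4.2]{AMS08}. A MOTS is \emph{stable} if $\lambda\ge0$ on each component, and \emph{strictly stable} if $\lambda>0$ on each component.

A \emph{chart} is a local diffeomorphism $e:S\times[-1,1]\to M$. Fix $m\ge n+3$. For $u\in H^m(S)$ with $|u|<1$, let $\iota_u(p)=e(p,u(p))$. Let $V$ be the derivative of $e$ in its last variable, and choose $\nu$ so that $\rho:=\langle V,\nu\rangle>0$. We write $\Theta(\zeta,t,u)\in H^{m-2}(S)$ for the null expansion of $\iota_u$ in the slice $M_t$ of $\bg_\zeta$. Then
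\begin{equation}\label{DTheta}
D_u\Theta\,\phi=L(\rho\phi)+\phi\,V^\top(\theta).
\end{equation}
Zeros of $\Theta$ are smooth, by elliptic regularity. Up to reparametrization, countably many charts suffice to represent all two-sided closed immersed hypersurfaces.

\begin{defn}\label{def:fold}
A connected MOTS is a \emph{fold} if $D_{(t,u)}\Theta$ is surjective, so that the nearby zeros $(t,u)$ form a smooth curve, and $t$ has a nondegenerate critical point on this curve at the given MOTS. A connected MOTS is \emph{simple} if no two distinct points of $S$ have the same image, the same normal, and the same germ of image hypersurface.
\end{defn}

Being a fold does not depend on the chart. By the implicit function theorem, being nondegenerate or a fold is an open condition on the zeros $(\zeta,t,u)$ of $\Theta$.

The set of points having a partner as in the definition of simplicity is open, and it is closed by unique continuation. So a connected MOTS that is not simple is a multiple cover. In particular, a connected MOTS is simple if it has an \emph{injective point}, meaning a point $p$ with $\iota^{-1}(\iota(p))=\{p\}$. Having an injective point is an open condition on immersions.

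\subsection{The linearized constraints}

Fix vacuum data $(g,k)$. We use the variations that preserve $\tr k$, namely
\[
\V=\{\alpha=(h,w)\in H^\infty_{-q}\times H^\infty_{-q-1}:\ \tr w=\langle h,k\rangle\},\qquad \K=\V\cap\ker D\Phi .
\]
Let $\|\alpha\|_s$ be the norm of $H^{s+2}_{-q}\times H^{s+1}_{-q-1}$, and let $\mathfrak LX$ be the trace-free part of $L_Xg$. Suppose that a distribution $\xi=(f,X)$ annihilates $D\Phi(\alpha)$ for all $\alpha\in\V$ compactly supported in an open set $U$. Testing first with $h=0$ and then with general $h$, we find that on $U$,
\begin{equation}\label{adjoint}
\mathfrak LX=-4f\mathring k,\qquad \nabla^2f=\Ric*f+k*k*f+k*\nabla X+\nabla k*X .
\end{equation}
Here $\mathring k$ is the trace-free part of $k$, and $*$ denotes a sum of contractions. Since $n\ge3$, the tensor $\nabla^3X$ is a linear combination of contractions of $\nabla^2\mathfrak LX$ and $\nabla(\Rm*X)$, as in \cite{CO}. Therefore $W=(f,\nabla f,X,\nabla X,\nabla^2X)$ solves a system
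\begin{equation}\label{prolong}
\nabla W=B*W
\end{equation}
whose coefficients $B$ are smooth on all of $M$. In particular, $\xi$ is smooth on $U$.

\begin{lem}\label{vanishing}
Suppose that $U$ is connected and contains a neighborhood of infinity in some end, and that $\xi\in(H^s_{-q-2})^*$ for some $s\ge0$. Then $\xi=0$ on $U$.
\end{lem}

\begin{proof}
If not, then $W$ vanishes nowhere on $U$, by \eqref{prolong}. In Cartesian components on the end, set
\[
W_\ve=(\ve f,\ r\partial f,\ \ve^2X,\ \ve r\partial X,\ r^2\partial^2X).
\]
The equations give $r^2|\partial^2f|+r^3|\partial^3X|\le Cr^{-q}|W_1|$. Hence
\[
r\partial_r|W_\ve|^2\ge-(C\ve+C_\ve r^{-q})|W_\ve|^2 ,
\]
and so $|W_1|\ge c_\ve r^{-C\ve}$ near infinity for every small $\ve>0$.

On the other hand, rescale the annulus $\{R<r<2R\}$ to unit size. The rescaled $\xi$ has $H^{-s}$ norm $O(R^{q+2-n})$. On the unit annulus,
\[
\|f\|_{H^2}+\|X\|_{H^3}\le C\big(\|\partial^2f\|_{L^2}+\|\partial^3X\|_{L^2}+\|\xi\|_{H^{-s}}\big),
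\]
and the first two terms on the right can be absorbed for large $R$. So the average of $|W_1|^2$ over $\{R<r<2R\}$ is $O(R^{2(q+2-n)})$. Since $q<n-2$, this contradicts the lower bound.
\end{proof}

As in \cite{CS}, we solve the constraints using conformal variations and finitely many others. Let
\[
Q(v,Z)=(vg,\ vk+\mathfrak LZ)\in\V,\qquad P=D\Phi\circ Q .
\]
The principal part of $P$ is $(-(n-1)\Delta v,\Div\mathfrak LZ)$. Thus $P$ is elliptic, and since $0<q<n-2$ it is Fredholm from $H^{s+2}_{-q}$ to $H^s_{-q-2}$ \cite{LM}. By Lemma~\ref{vanishing}, the images under $D\Phi$ of the compactly supported elements of $\V$ are dense in $H^0_{-q-2}$. So finitely many of them span a complement to the range of $P$. By elliptic regularity, we obtain a linear map $\mathcal R:H^\infty_{-q-2}\to\V$ with
\[
D\Phi\circ\mathcal R=\mathrm{id},\qquad \|\mathcal Ry\|_s\le C_s\|y\|_{H^s_{-q-2}}\quad\text{for all }s\ge0 .
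\]
Here $\mathcal Ry$ is the sum of some $Q(v,Z)$ and an element of a fixed finite-dimensional space of smooth, compactly supported variations.

\begin{lem}[Multipliers]\label{multiplier}
Let $F$ be a linear functional on $\V$ that is continuous for $\|\cdot\|_s$, is supported in a compact set $K$, and vanishes on $\K$. Then $F=\xi\circ D\Phi$ for some $\xi\in(H^s_{-q-2})^*$. This $\xi$ solves \eqref{adjoint} on $M\setminus K$ and vanishes on every unbounded component of $M\setminus K$.
\end{lem}

\begin{proof}
Since $\alpha-\mathcal RD\Phi(\alpha)\in\K$, we may take $\xi=F\circ\mathcal R$. Now apply Lemma~\ref{vanishing}.
\end{proof}

\begin{prop}\label{families}
Let $\zeta\in\X$ have data $(g,k)$.
\begin{enumerate}
\item Every finite-dimensional subspace of $\K$ is tangent to the data of a smooth family through $\zeta$.
\item Any finitely many smooth families through $\zeta$ are, near the origin, restrictions of a single smooth family.
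\end{enumerate}
\end{prop}

\begin{proof}
For a function $\tau$, let $\Pi_\tau(g',k')=(g',k'+\frac1n(\tau-\tr_{g'}k')g')$. Each pair near $(g,k)$ can be written uniquely as $\Pi_\tau((g,k)+\kappa+\mathcal Ry)$, where $\tau$ is its mean curvature and $\kappa\in\K$. The derivative of its constraints with respect to $y$, at the base point, is the identity. So for a fixed $s>n$, the implicit function theorem solves the constraints by a smooth map $y=y(\kappa,\tau)\in H^s_{-q-2}$. The derivative of this map in $\kappa$ vanishes at the base point.

The equation being solved is a quasilinear elliptic system for the conformal variables $(v,Z)$. Hence $y\in H^\infty_{-q-2}$ when $\kappa$ and $\tau$ lie in the corresponding $H^\infty$ spaces. The linearization at $y$ is then invertible on every $H^{s'}_{-q-2}$ with $s'\ge s$, which gives smooth dependence in all norms. Thus $\kappa$ (in the maximal gauge) or $(\kappa,\tau,N,\beta)$ (in a wave gauge) are local coordinates on $\X$ that preserve smooth families. Part (1) follows, and for (2) we add the displacements in these coordinates.
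\end{proof}

\section{Transversality theorems}

\subsection{A genericity criterion}

The following version of the Sard--Smale argument differentiates only along finite-dimensional families of smooth states. The loss of derivatives in the evolution is therefore harmless.

\begin{lem}\label{criterion}
Let $Y$ and $E$ be separable Banach spaces and let $\mathcal O\subset\X\times Y$ be open. Let $G:\mathcal O\to E$ and $D_yG$ be continuous, with $D_yG$ Fredholm, and let $(a,y)\mapsto G(\zeta_a,y)$ be smooth for each smooth family. Suppose that for every $\zeta$ in a dense subset of $\X$, and every zero $(\zeta,y)$ of $G$, some smooth family through $\zeta$ makes $D_{(a,y)}G$ surjective at $(0,y)$. Then for all $\zeta$ in a residual set, $D_yG$ is surjective at every zero $(\zeta,y)$.
\end{lem}

\begin{proof}
By the implicit function theorem, the zeros near a given zero lie on a continuous graph over $\zeta$ and the finite-dimensional kernel of $D_yG$. So each zero has a neighborhood $U\times C\subset\mathcal O$, with $U$ open and $C$ closed, in which the zero set projects properly to $U$. Countably many such neighborhoods cover the zero set. The set of $\zeta\in U$ having a zero in $C$ at which $D_yG$ is not surjective is closed in $U$. It suffices to show that it has empty interior.

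Let $\zeta\in U$ belong to the dense subset. Its zeros in $C$ form a compact set. By Proposition~\ref{families}(2), a single family makes $D_{(a,y)}G$ surjective at all of them. By properness, the same holds at all zeros $(a,y)$ with $y\in C$ and $a$ small. The zeros at which $D_{(a,y)}G$ is surjective form a smooth finite-dimensional manifold. By Sard's theorem, the projection $(a,y)\mapsto a$ on this manifold has regular values arbitrarily near $0$. For such $a$, $D_yG$ is surjective at every zero in $C$.
\end{proof}

\subsection{Jets of surfaces}

We say that a tensor is \emph{flat} at $p$ if it vanishes to infinite order there. We prove Theorem~\ref{shear} together with a companion statement, which will control the self-intersections of MOTS.

\begin{thm}\label{jets}
For all $\zeta$ in a residual set $\mathcal G\subset\X$, the following hold.
\begin{enumerate}
\item No null second fundamental form of a spacelike submanifold of codimension two in $\bg_\zeta$ is flat at any point.
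\item There is no hypersurface $S$ in a slice of $\bg_\zeta$ on which $H$ and $\tr_Sk$ are both flat at some point.
\end{enumerate}
\end{thm}

We first show that the jets in question can be varied freely.

\begin{lem}\label{formal}
Let $S$ be a hypersurface through a point $p$ in local vacuum data. Let $a$ be a function and $b$ a symmetric $2$-tensor on $S$. Near $p$ there is $\alpha=(h,w)$ such that $\tr w=\langle h,k\rangle$, $D\Phi(\alpha)$ is flat at $p$, and along $S$,
\[
h=0,\qquad \delta A=a\,g|_{TS},\qquad w|_{TS}=b .
\]
\end{lem}

\begin{proof}
Let $z$ be the signed distance to $S$. Take $h_0=2azg$, and extend $b$ to a tensor $w_0$, using the component $w_0(\partial_z,\partial_z)$ to meet the trace condition. Since $P$ is elliptic, $S$ is noncharacteristic for it. By a Taylor expansion in $z$ and Borel's lemma, there are $v,Z=O(z^2)$ such that $P(v,Z)+D\Phi(h_0,w_0)$ vanishes to infinite order on $S$. Set $\alpha=(h_0,w_0)+Q(v,Z)$. The added terms are $O(z^2)$ in $h$ and $O(z)$ in $w$.
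\end{proof}

\begin{lem}\label{Runge}
Let $(g,k)$ be vacuum data on $M$. Suppose that $\alpha\in\V$ and that $D\Phi(\alpha)$ is flat at $p$. Then every finite jet of $\alpha$ at $p$ is the jet of an element of $\K$.
\end{lem}

\begin{proof}
Let $F$ be a linear functional of a finite jet at $p$ that vanishes on $\K$. Since $M\setminus\{p\}$ is connected, the multiplier of Lemma~\ref{multiplier} is supported at $p$. Hence $F(\alpha)=\xi(D\Phi(\alpha))=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{jets}]
Let $D_\ell$ be the dimension of the space of polynomials of degree at most $\ell$ in $n-1$ variables. Since $D_{\ell+2}/D_\ell\to1$ and $\frac{n(n-1)}2\ge3$, we can fix $\ell$ such that
\begin{equation}\label{count}
n+D_{\ell+2}<2D_\ell,\qquad n-1+2D_{\ell+2}<\tfrac{n(n-1)}2D_\ell .
\end{equation}
In countably many coordinate systems, every germ of a submanifold can be written as a graph.

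For (2), let $y$ consist of a time $t$, a base point in $\mathbb R^{n-1}$, and the $(\ell+2)$-jet there of a graph in $M_t$. Let $G(\zeta,y)$ be the $\ell$-jet of $(H,\tr_Sk)$. By Lemmas~\ref{formal} and \ref{Runge} and Proposition~\ref{families}(1), some smooth family makes $D_aG$ surjective. By \eqref{count}, $D_yG$ is never surjective. So Lemma~\ref{criterion} shows that $G(\zeta,\cdot)$ has no zeros for $\zeta$ in a residual set.

For (1), let $y$ consist of a base point in $\mathbb R^{n-1}$ and the $(\ell+2)$-jet there of a spacelike graph $S$ of codimension two. Let $G(\zeta,y)$ be the $\ell$-jet of $\chi$, for one of the two null normals. By \eqref{count}, it again suffices to verify the surjectivity hypothesis of Lemma~\ref{criterion} at a zero. Let $p\in M_t$ be the corresponding point. At a zero, the scaling of the null normal does not affect surjectivity.

We use the formal Cauchy problem. Relative to any spacelike hypersurface through $p$, a metric variation $\bh$ can be made purely spatial in Gaussian coordinates by adding $L_Z\bg$, with $Z=0$ on the hypersurface. The spatial components of $D\Ric(\bh)=0$ then determine all higher normal derivatives of $\bh$ from the induced variation of the data, and the Bianchi identity propagates the constraints. This has two consequences.
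\begin{itemize}
\item A variation of the data whose linearized constraints are flat at $p$ is induced by some $\bh$ with $D\Ric(\bh)$ flat at $p$.
\item If two such $\bh$ induce variations of the data with the same $j$-jet at $p$, then their $j$-jets differ by that of some $L_Z\bg$.
\end{itemize}

Apply the first fact and Lemma~\ref{formal}, with $a=0$, in any spacelike hypersurface containing $S$. We obtain $\bh$ with $D\Ric(\bh)$ flat at $p$ and with $\delta\chi=b$ on $S$, where $b$ is arbitrary.

Next we pass to the slice $M_t$. Adding $L_{f\bn}\bg$ to $\bh$ changes the variation of $\tr k$ on $M_t$ by $\Delta f$ plus lower order terms. So we can choose $f$ to make this variation flat at $p$. After a flat correction and a cutoff, the induced variation of the data on $M_t$ satisfies the hypotheses of Lemma~\ref{Runge}. By Proposition~\ref{families}(1) and the second fact, there is a smooth family whose metric variation has the same $(\ell+1)$-jet at $p$ as $\bh+L_Z\bg$, for some $Z$.

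The effect of $L_Z\bg$ on $G$ is the same as that of moving $S$ and $p$ along $Z$, so it lies in the range of $D_yG$. Hence the $\ell$-jet of $b$ lies in the range of $D_{(a,y)}G$. Letting $b$ run over a basis of jets and using Proposition~\ref{families}(2) completes the proof.
\end{proof}

\subsection{Degenerate MOTS}

We now turn to Theorem~\ref{folds}. The first step is to find a piece of the surface that can be reached from infinity.

\begin{lem}\label{exposed}
Let $\zeta\in\mathcal G$, and let $\iota:S\to M_t$ be a simple MOTS. Then $\iota$ has an injective point whose image lies on the boundary of an unbounded component of $M\setminus\iota(S)$.
\end{lem}

\begin{proof}
Let $Z\subset M$ be the compact set of multiple points of $\iota$. Two sheets that meet transversally do so in codimension two. Near a tangency, write the two sheets as graphs of functions $f_1$ and $f_2$. We claim that $f_1-f_2$ is nowhere flat. If the normals agree, then $f_1-f_2$ solves a linear elliptic equation, and flatness would contradict simplicity by strong unique continuation \cite{Aronszajn}. If the normals are opposite, flatness would make both $\tr_Sk+H$ and $\tr_Sk-H$ flat on the first sheet, contrary to Theorem~\ref{jets}(2).

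Each zero of $f_1-f_2$ is therefore a regular zero of one of its partial derivatives. So $Z$ lies in a countable union of submanifolds of codimension two. It follows that $M\setminus Z$ is connected and that $\iota(S)\not\subset Z$. Let $E$ be an unbounded component of $M\setminus\iota(S)$. If $\partial E\subset Z$, then $E$ is open and closed in $M\setminus Z$. This gives $E=M\setminus Z$, which is impossible because $\iota(S)\not\subset Z$.
\end{proof}

Fix a chart with $S$ connected. On the open set where $t\in I_\zeta$, $|u|<1$, and $\iota_u$ has an injective point, define
\[
G(\zeta;t,u,\phi)=\big(\Theta,\ D_u\Theta\,\phi,\ \|\phi\|_{L^2}^2-1\big)\in H^{m-2}(S)\times H^{m-2}(S)\times\mathbb R .
\]
Here $\phi\in H^m(S)$, and the $L^2$ norm uses a fixed measure. This is the usual extended system for turning points \cite{MS}. Its zeros correspond to degenerate MOTS, and $D_{(t,u,\phi)}G$ is Fredholm of index zero.

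\begin{prop}\label{key}
Let $\zeta\in\mathcal G$. At each zero of $G(\zeta;\cdot)$, some smooth family through $\zeta$ makes $D_{(a,t,u,\phi)}G$ surjective.
\end{prop}

\begin{proof}
The range of $D_{(t,u,\phi)}G$ is closed and has finite codimension. Let $(\psi_1,\psi_2,c)$ be a continuous functional that annihilates this range, and also annihilates the variations of $G$ induced by all $\alpha\in\K$ on the slice $M_t$. By Proposition~\ref{families}(1), it suffices to show that this functional is zero.

Varying $\phi$ in the direction of $\phi$ gives $c=0$. General variations of $\phi$ then give $L^*\psi_2=0$, so $\psi_2$ is smooth. Varying $u$ shows that $L^*\psi_1$ is smooth, so $\psi_1$ is smooth too.

For any $\alpha=(h,w)\in\V$, define
\[
F(\alpha)=\int_S\psi_1\,\delta\theta+\psi_2\,\delta\big(L(\rho\phi)+\phi V^\top(\theta)\big).
\]
Here the immersion is held fixed, and $L$ is regarded as \emph{defined} by the right side of \eqref{L}. Elements of $\K$ are tangent to families of vacuum data, along which \eqref{DTheta} holds. Hence $F$ vanishes on $\K$.

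The point of using \eqref{L} is that the integrand involves only $h$, $\nabla h$, $w$, and their derivatives \emph{tangent} to $S$. After integration by parts on $S$, the trace theorem shows that $F$ is continuous for $\|\cdot\|_0$. Lemma~\ref{multiplier} therefore gives
\begin{equation}\label{Fxi}
F(\alpha)=\int_M\xi\cdot D\Phi(\alpha),\qquad \xi=(f,X)\in L^2_{\mathrm{loc}} .
\end{equation}
By Lemma~\ref{exposed}, there is a small ball $U$ that meets $\iota(S)$ in a single embedded sheet $S_0$, such that $S_0$ divides $U$ into two half-balls and $\xi=0$ on one of them. By Theorem~\ref{jets}(1), $\chi\ne0$ on a dense subset of $S_0$.

We first show that $\psi_2=0$. Let $z$ be the signed distance to $S_0$. Let $b$ be a trace-free symmetric tensor, compactly supported in $U$, with $b(\nabla z,\cdot)=0$. Choose $\eta\in C_c^\infty(\mathbb R)$ with $\eta(0)=1$, and set $\alpha_\ve=(0,\eta(z/\ve)b)\in\V$. No derivative of $\eta$ appears in
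\[
D\Phi(\alpha_\ve)=\eta(z/\ve)\big(-2\langle k,b\rangle,\ \Div b\big),
\]
so this tends to zero in $L^2$ as $\ve\to0$. By \eqref{Fxi}, $F(\alpha_\ve)\to0$. On $S$, however, $\alpha_\ve$ leaves $g$, $\theta$, $\omega$, and $\tr k$ unchanged to first order, and $\delta\chi=b$. So by \eqref{L},
\[
F(\alpha_\ve)=-\int_{S_0}\psi_2\,\rho\phi\,\langle\chi,b\rangle
\]
for every $\ve$. Since $\chi$ is trace-free, $\psi_2\phi\chi=0$ on $S_0$. By unique continuation, $\phi$ vanishes on no open set. Hence $\psi_2=0$ on $S_0$, and by unique continuation again, $\psi_2\equiv0$.

It follows that $L^*\psi_1=0$ and $F(\alpha)=\int_S\psi_1\delta\theta$. On the second half-ball, $\xi$ solves \eqref{adjoint}. Integrating \eqref{prolong} along normal geodesics shows that it extends smoothly up to $S_0$ from that side. We write $(f,X)$ for this extension.

Let $\alpha\in\V$ be supported in $U$, with $h=0$ along $S_0$. Then on $S_0$,
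\[
\tr w=0,\qquad (\Div h-d\tr h)(\nu)=-\tr_S\nabla_\nu h=-2\,\delta H .
\]
Integrate by parts in \eqref{Fxi} over the second half-ball. The interior term vanishes by the adjoint equation, and we obtain
\[
\pm\int_{S_0}\psi_1(\delta H+\tr_Sw)=\int_{S_0}-2f\,\delta H+w(X^\top,\nu)-\langle X,\nu\rangle\tr_Sw ,
\]
where the sign depends on the side. The quantities $\delta H$, $\tr_Sw$, and $w(\nu,\cdot)|_{TS}$ can be prescribed independently. Therefore
\begin{equation}\label{jump}
X=2f\nu,\qquad \psi_1=\mp2f\qquad\text{on }S_0 .
\end{equation}
In particular, $(L_Xg)|_{TS}=4fA$. The first equation of \eqref{adjoint} says that $L_Xg+4fk$ is a multiple of $g$. Its restriction to $TS$ is $4f\chi$, which is trace-free. So $f\chi=0$ on $S_0$. By \eqref{jump}, $\psi_1=0$ on $S_0$, and unique continuation gives $\psi_1\equiv0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{folds}]
Apply Lemma~\ref{criterion} and Proposition~\ref{key} in each of countably many charts. We obtain a residual subset of $\mathcal G$ on which $D_{(t,u,\phi)}G$ is surjective, and hence invertible, at every zero. Let $\zeta$ belong to this set. A degenerate simple MOTS has an injective point by Lemma~\ref{exposed}, so it gives a zero $(t,u,\phi)$ in one of the charts.

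Surjectivity of the first component says that $D_{(t,u)}\Theta$ is onto. The nearby MOTS therefore form a smooth curve $(t(\sigma),u(\sigma))$, whose tangent at $\sigma=0$ we may take to be $(0,\phi)$. Differentiating $\Theta=0$ twice gives
\[
t''(0)\,\partial_t\Theta+D_u\Theta\,u''(0)+D_u^2\Theta(\phi,\phi)=0 .
\]
If $t''(0)=0$, then $(0,\phi,u''(0)+c\phi)$ lies in the kernel of $D_{(t,u,\phi)}G$ for a suitable constant $c$. This is impossible, so the MOTS is a fold.
\end{proof}

\section{The generic apparent horizon}

\subsection{Limits of apparent horizons}

Let $n=3$ and choose an end of $M$. A \emph{trapped domain} in $M_t$ is an open set whose boundary is smooth and compact, with $\theta\le0$ for the outward normal. We require it to omit a neighborhood of infinity in the chosen end and to contain one in every other end. Let $\T_t$ be the union of the trapped domains, so that $\Sigma_t=\partial\T_t$.

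Large coordinate spheres are strict barriers, locally uniformly in $(\zeta,t)$. So the following known results apply; see \cite[Theorems 6.3, 6.5, 7.3]{AM} and \cite[Theorems 2.1, 2.2, 3.1]{AMMS}.

\begin{thm}[Andersson--Metzger, Andersson--Mars--Metzger--Simon]\label{known}
The set $\T_t$ is empty, or it is a trapped domain whose boundary is a stable MOTS. Locally uniformly in $(\zeta,t)$, the surfaces $\Sigma_t$ lie in a compact set and have bounded area and second fundamental form, and there is $z_0>0$ such that $(p,z)\mapsto\exp_p(z\nu)$ embeds $\Sigma_t\times[0,z_0)$. Finally, $J^+(\T_t)\cap M_{t'}\subset\T_{t'}$ for $t<t'$.
\end{thm}

Suppose that $(\zeta_j,t_j)\to(\zeta,t)$ with $t\in I_\zeta$. By these bounds and elliptic regularity, a subsequence of the apparent horizons consists of normal graphs, converging smoothly to zero, over an immersed stable MOTS $\iota:S\to M_t$. We call $\iota$ a \emph{limit horizon}. The surface $S$ may be disconnected or empty.

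After decreasing $z_0$, the outer collar map of $\iota$ is a local diffeomorphism on $S\times(0,z_0)$ and a limit of embeddings. So it is injective there. Thus distinct points of $S$ cannot have the same image and the same normal, and every component of $\iota$ is simple. The sheets of $\iota$ cannot meet transversally either, so any self-intersection is a tangency with opposite normals.

Along a subsequence, the functions $\dist(\cdot,\T_{t_j})$ converge locally uniformly to a function $d$, where $d\equiv\infty$ if $S$ is empty. We have
\begin{equation}\label{dist}
\{d=z\}=\{\exp_{\iota(p)}(z\nu(p)):p\in S\}\qquad\text{for }0<z<z_0 ,
\end{equation}
since the same holds along the sequence. In particular, $d$ determines $\iota$ up to reparametrization.

From now on, when $\zeta$ is fixed, we identify its slices along their normal curves. Then $\beta=0$, and $\T_t$ increases with $t$. Call a connected stable MOTS \emph{good} if $\chi\not\equiv0$ and it is nondegenerate or a fold.

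\begin{lem}\label{local}
Let $\iota$ be a good MOTS in $M_{t_0}$. The nearby MOTS form a smooth curve of normal graphs $u(\sigma)$ in the slices $M_{t(\sigma)}$, with $u(0)=0$ and $\partial_\sigma u>0$. One of the following holds.
\begin{enumerate}
\item $\iota$ is strictly stable, $t(\sigma)=t_0+\sigma$, and the tube swept out is spacelike near $\iota$.
\item $\iota$ is a fold, and for some $\phi>0$ with $L\phi=0$ and constants with $cc'>0$,
\[
t=t_0+c\sigma^2+O(\sigma^3),\qquad u=\sigma\phi+O(\sigma^2),\qquad \lambda=c'\sigma+O(\sigma^2).
\]
\end{enumerate}
\end{lem}

\begin{proof}
The curve exists by the implicit function theorem or by the definition of a fold. Its normal velocity has the form $t'N\bn+v\nu$, so \eqref{Ray} gives
\begin{equation}\label{velocity}
L(v-t'N)=t'N|\chi|^2 .
\end{equation}
If $\lambda>0$, then $\iota$ is nondegenerate and we may take $t'=1$. Equation \eqref{velocity} then gives $v>N$, which proves (1).

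If $\lambda=0$, then $\iota$ is a fold and $u'(0)=\phi$ is a principal eigenfunction, which we take to be positive. Pairing \eqref{velocity} with a positive principal eigenfunction $\psi_\sigma$ of $L^*$ gives
\[
\lambda(\sigma)\int_S\psi_\sigma(v-t'N)=t'(\sigma)\int_S\psi_\sigma N|\chi|^2 .
\]
Both integrals are positive at $\sigma=0$, and $t'(\sigma)=2c\sigma+O(\sigma^2)$. This proves (2).
\end{proof}

\subsection{Proof of the structure theorem}

\begin{proof}[Proof of Theorem~\ref{horizon}]
Call $\zeta\in\X_T$ \emph{regular} if every component of every limit horizon of $\bg_\zeta$, taken along times in $[0,T]$, is good. Constant sequences of times are allowed.

We claim that the regular states contain an open dense subset of $\X_T$. Let $\zeta\in\X_T$ satisfy the conclusions of Theorems~\ref{folds} and \ref{shear}. Such states are dense. Suppose that $\zeta_j\to\zeta$, where $\zeta_j$ is not regular. By a diagonal argument, a subsequence of the offending components converges smoothly to a component of a limit horizon in $\bg_\zeta$. This component is simple, and hence good. But goodness is an open condition among stable MOTS, which is a contradiction. So $\zeta$ has a neighborhood of regular states.

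Now let $\zeta$ be regular and let $t_0\in[0,T]$. Since $\T_t$ is monotone, $\dist(\cdot,\T_t)$ has a limit as $t$ tends to $t_0$ from either side within $[0,T]$. By \eqref{dist}, the limit horizons $\Sigma^+$ from the future and $\Sigma^-$ from the past are unique. Thus for all $t$ near $t_0$ on the appropriate side, $\Sigma_t$ is a small graph over $\Sigma^\pm$. Each of its components is then a \emph{stable} member of one of the curves in Lemma~\ref{local}.

Consider first $t>t_0$. Over a strictly stable component of $\Sigma^+$, the horizon is given by $\sigma=t-t_0$. At a fold component we must have $c>0$, since there are nearby MOTS at later times. Of the two solutions of $t(\sigma)=t$, only the positive one is stable. It is strictly stable, and it is a smooth function of $\sqrt{t-t_0}$. This proves (3).

Consider next $t<t_0$. At a fold component of $\Sigma^-$ we would have $c<0$, and the horizon would be the solution of $t(\sigma)=t$ with $\sigma<0$. The solution with $\sigma>0$ is a MOTS in the same slice which lies strictly outside this component of $\Sigma_t$. For $t$ near $t_0$, it lies in the embedded outer collar of $\Sigma_t$. We could then enlarge $\T_t$ to a bigger trapped domain, which is absurd. So $\Sigma^-$ is strictly stable, and $\Sigma_t$ is the graph over it of a negative function $u_t$.

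We show that $\Sigma^-$ is embedded. Otherwise, two points $p\ne p'$ have the same image and opposite normals. The point of $\Sigma_t$ over $p$ then lies in the outer collar of the sheet through $p'$. By \eqref{dist}, the function $d$ associated with $\Sigma^-$ equals $|u_t(p)|>0$ there. But $d=0$ on the closure of $\T_t$, by monotonicity. This is a contradiction.

Let $\mathcal J$ be the set of $t_0\in(0,T)$ at which $\Sigma^+$ fails to be embedded or fails to be strictly stable. We have shown that every point of $[0,T]$ has a punctured neighborhood in $[0,T]$ on which $\Sigma_t$ is a smooth family of embedded, strictly stable MOTS. Hence $\mathcal J$ is finite. For $t_0\in\mathcal J$ we have $\Sigma^+\ne\Sigma^-$, because $\Sigma^-$ is embedded and strictly stable. At a self-intersection of $\Sigma^+$, the sheets are tangent with opposite normals and disjoint outer collars, so they touch from the inside. If $\Sigma^+$ is embedded, then it bounds a trapped domain, which contains $\T_{t_0}$ by monotonicity. So $\Sigma^+=\Sigma_{t_0}$. This proves (2).

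Finally, let $t_0\in(0,T)\setminus\mathcal J$. Then $\Sigma^+=\Sigma_{t_0}$ is strictly stable. Its continuation to times $t<t_0$ bounds trapped domains $\Omega_t\subset\T_t\subset\T_{t_0}$, and these exhaust $\T_{t_0}$ as $t\uparrow t_0$. By \eqref{dist}, $\Sigma^-=\Sigma_{t_0}$ as well. So on both sides of $t_0$, the horizon coincides with the spacelike tube of Lemma~\ref{local}(1). This proves (1).
\end{proof}

\begin{rk}\label{contact}
At a point of self-contact, write the sheets as graphs $f_1\ge f_2$ with upward and downward normals, respectively. Then $H_1+H_2=-\Delta(f_1-f_2)\le0$ at that point. Both mean curvatures equal $-\tr_Sk$ there, so the inner expansion is $\tr_Sk-H=2\tr_Sk\ge0$.
\end{rk}

\appendix

\section{Dependence of the evolution on the initial state}\label{app}

Well-posedness in wave gauge is classical, and for weighted spaces we refer to \cite{CO,Karp}. For maximal foliations, see \cite{Bartnik,CK}. Here we explain why the classes of Section~\ref{S2} are preserved, and how Proposition~\ref{evolution} in the maximal gauge reduces to the wave gauge.

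\begin{proof}[Proof of Proposition~\ref{evolution}]
In a wave gauge, $\gamma=\bg-\hat\bg$ solves the reduced equation
\[
\bg^{\mu\nu}\hat\nabla_\mu\hat\nabla_\nu\gamma=\hat\nabla\gamma*\hat\nabla\gamma+\widehat{\Rm}*\bg ,
\]
where the contractions may involve $\bg$ and $\bg^{-1}$. The Bianchi identity propagates the gauge condition.

Relative to $-dt^2+\overline g$, the Christoffel symbols of a slab lie in $H^\infty_{-q}$. Those with a spatial lower index lie in $H^\infty_{-q-1}$, and hence so does the curvature. The state and the gauge condition therefore determine Cauchy data $(\gamma,\hat\nabla\gamma)\in H^\infty_{-q}\times H^\infty_{-q-1}$.

The equation is a symmetric hyperbolic system for $(\gamma,\hat\nabla\gamma)$. Powers of $r$ have bounded logarithmic derivatives, and each spatial derivative of a coefficient gains a factor $r^{-1}$. So the usual energy estimates hold in $H^s_{-q}\times H^s_{-q-1}$. They give existence, uniqueness, and stability on compact time intervals, with an existence time controlled by one fixed $s$. Applied to the equations for derivatives with respect to parameters, they give smooth dependence. Finally, $k=-N\nabla^2t|_{TM_t}$ lies in $H^\infty_{-q-1}$, so the solution is a slab.

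Now suppose that one slice of a vacuum slab is maximal. The evolution equation
\[
(\partial_t-\beta)\tr k=\Delta N-|k|^2N
\]
shows that $\tr k\in C^\infty(I;H^\infty_{-q-2})$, with the same dependence on the initial state. Consequently, the mean curvature of the graph of $t+u$ is a smooth map from $(t,u)\in I\times H^{s+2}_{-q}$, with $u$ small, to $H^s_{-q-2}$, for large $s$. At a maximal slice, its derivative in $u$ is $u\mapsto(\Delta-|k|^2)(Nu)$. This is an isomorphism, because $0<q<n-2$.

The implicit function theorem and elliptic regularity now give maximal graphs $t+u(t,\cdot)$, with $u(t,\cdot)\in H^\infty_{-q}$ depending smoothly on $t$. Their lapse $N'$ solves $\Delta N'=|k|^2N'$ and tends to $1$ at infinity. So it is positive, and the graphs foliate. Flowing along their normals removes the shift and preserves the class of slabs.

Taking $\hat\bg=-dt^2+\overline g$, this construction proves local existence in the maximal gauge. For dependence on the data, take $\hat\bg$ to be the given maximal slab. Nearby maximal data evolve in this wave gauge to nearby slabs over a neighborhood of $J$, and the implicit function theorem applies at $(t,0)$ for every $t\in J$.

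For uniqueness, embed two maximal slabs with the same data in a common development. Since $N\to1$ and $\nabla N\to0$ at infinity, slices with the same label $t$ are asymptotic to each other. For $t$ near $t_0$, the time function of the first slab, restricted to the slice $M_t$ of the second, thus tends to $t$ at infinity. If it were not constant, then two maximal slices would touch from one side without coinciding, contrary to the strong maximum principle. So the foliations agree near $t_0$, and by continuation they agree on their common interval.
\end{proof}

\begin{thebibliography}{AMMS09}

\bibitem[AEM11]{AEM} L.~Andersson, M.~Eichmair, and J.~Metzger, \emph{Jang's equation and its applications to marginally trapped surfaces}, Contemp. Math. \textbf{554} (2011), arXiv:1006.4601.

\bibitem[AM09]{AM} L.~Andersson and J.~Metzger, \emph{The area of horizons and the trapped region}, Comm. Math. Phys. \textbf{290} (2009), 941--972.

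\bibitem[AMMS09]{AMMS} L.~Andersson, M.~Mars, J.~Metzger, and W.~Simon, \emph{The time evolution of marginally trapped surfaces}, Classical Quantum Gravity \textbf{26} (2009), 085018.

\bibitem[AMS05]{AMS05} L.~Andersson, M.~Mars, and W.~Simon, \emph{Local existence of dynamical and trapping horizons}, Phys. Rev. Lett. \textbf{95} (2005), 111102.

\bibitem[AMS08]{AMS08} L.~Andersson, M.~Mars, and W.~Simon, \emph{Stability of marginally outer trapped surfaces and existence of marginally outer trapped tubes}, Adv. Theor. Math. Phys. \textbf{12} (2008), 853--888.

\bibitem[Aro57]{Aronszajn} N.~Aronszajn, \emph{A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order}, J. Math. Pures Appl. \textbf{36} (1957), 235--249.

\bibitem[Bar84]{Bartnik} R.~Bartnik, \emph{Existence of maximal surfaces in asymptotically flat spacetimes}, Comm. Math. Phys. \textbf{94} (1984), 155--175.

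\bibitem[BCO26]{BCO} I.~Booth, G.~Cox, and C.~M.~Okpala, \emph{Black hole evolutions: Lessons from bifurcation theory}, arXiv:2605.30458.

\bibitem[BCS05]{BCS} R.~Beig, P.~T.~Chru\'sciel, and R.~Schoen, \emph{KIDs are non-generic}, Ann. Henri Poincar\'e \textbf{6} (2005), 155--194.

\bibitem[CK93]{CK} D.~Christodoulou and S.~Klainerman, \emph{The global nonlinear stability of the Minkowski space}, Princeton University Press, 1993.

\bibitem[CO81]{CO} D.~Christodoulou and N.~O'Murchadha, \emph{The boost problem in general relativity}, Comm. Math. Phys. \textbf{80} (1981), 271--300.

\bibitem[CS06]{CS} J.~Corvino and R.~Schoen, \emph{On the asymptotics for the vacuum Einstein constraint equations}, J. Differential Geom. \textbf{73} (2006), 185--217.

\bibitem[ECS24]{ECS} V.~L.~Espinoza and I.~P.~Costa e Silva, \emph{On the genericity of singularities in spacetimes with weakly trapped submanifolds}, arXiv:2406.09651.

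\bibitem[Esp11]{Espinar} J.~M.~Espinar, \emph{Compactness theorems and degree theory for MOTS}, arXiv:1105.5805.

\bibitem[Kar09]{Karp} L.~Karp, \emph{On the well-posedness of the vacuum Einstein's equations}, arXiv:0906.2918.

\bibitem[Lar17]{Larsson} E.~Larsson, \emph{Generic metrics satisfy the generic condition}, arXiv:1701.07199.

\bibitem[LLU22]{LLU} D.~A.~Lee, M.~Lesourd, and R.~Unger, \emph{Density and positive mass theorems for initial data sets with boundary}, Comm. Math. Phys. \textbf{395} (2022), 643--677.

\bibitem[LM83]{LM} R.~Lockhart and R.~McOwen, \emph{On elliptic systems in $\mathbb R^n$}, Acta Math. \textbf{150} (1983), 125--135.

\bibitem[MS80]{MS} G.~Moore and A.~Spence, \emph{The calculation of turning points of nonlinear equations}, SIAM J. Numer. Anal. \textbf{17} (1980), 567--576.

\bibitem[Whi91]{White} B.~White, \emph{The space of minimal submanifolds for varying Riemannian metrics}, Indiana Univ. Math. J. \textbf{40} (1991), 161--200.

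\bibitem[XP26a]{XP1} Y.-C.~Xie and V.~Prasad, \emph{Universal structure of horizon formation in generic binary black hole mergers}, arXiv:2609.11819.

\bibitem[XP26b]{XP2} Y.-C.~Xie and V.~Prasad, \emph{A universal law for horizon formation in black hole mergers}, arXiv:2611.16168.

\end{thebibliography}
\end{document}
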